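\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Pfaff}{\operatorname{Pfaff}}
\newcommand{\ddt}{\frac{d}{dt}\Big|_{t=0}}
\begin{document}
\title{The decomposition of global conformal invariants:\\ A short proof.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short, self-contained proof of Alexakis's theorem, conjectured by Deser and Schwimmer: a scalar Riemannian invariant with conformally invariant integral is the sum of a local conformal invariant, a divergence and a multiple of the Pfaffian.

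The theorem is read off from two exactness statements in a double complex of natural tensors. Both reduce to counting indices in orthogonal invariants. For the second one, the reduction rests on the observation that linearized conformal structures form a self-dual module for the conformal algebra in degrees below the dimension.
\end{abstract}
\tableofcontents

\section{Introduction}

A global conformal invariant is an integral $\int_{M^n}P(g)dV_g$ whose value depends only on the conformal class of $g$. The integrand is required to be a linear combination of complete contractions
\begin{equation}
\label{contraction}
contr(\nabla^{(r_1)}R\otimes\dots\otimes\nabla^{(r_k)}R)
\end{equation}
of covariant derivatives of the curvature tensor. The weight of such a contraction, complete or partial, is $-\sum_i(r_i+2)$. Deser and Schwimmer \cite{ds} predicted the form of all such integrands, and Alexakis confirmed their prediction. Our aim is to give a simple proof of his result, which is Theorem 1.1 of \cite{a4}:

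\begin{theorem}
\label{main}
Let $P(g)$ be a linear combination of complete contractions (\ref{contraction}) of weight $-n$. Suppose that
$$\int_{M^n}P(e^{2\phi}g)dV_{e^{2\phi}g}=\int_{M^n}P(g)dV_g$$
for all closed Riemannian manifolds $(M^n,g)$ and all $\phi\in C^\infty(M^n)$. Then
$$P(g)=W(g)+\Div_iT^i(g)+c\cdot\Pfaff(R_{ijkl}),$$
where $c$ is a constant, $T^i(g)$ is a linear combination of partial contractions of weight $-n+1$ with one free index, and $W(g)$ is a linear combination of complete contractions of weight $-n$ with $W(e^{2\phi}g)=e^{-n\phi}W(g)$ for all $g$ and $\phi$.
\end{theorem}

The constant $c$ is implicit in \cite{a4} and explicit in \cite{a1}. If $n$ is odd there are no complete contractions of weight $-n$, and if $n=2$ then $P(g)$ is a multiple of the scalar curvature. So from now on $n=2m\ge4$.

Alexakis's proof occupies the series of papers that begins with \cite{a1}, and was published as the monograph \cite{book} together with the supplements \cite{tech}. It removes the terms of $P(g)$ one class at a time. It relies on the ambient metric and on the ``fundamental Proposition'' of \cite{a4}, which is proved by an induction on four parameters. We use none of these results. In particular we bypass that Proposition; we do not reprove it.

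\medskip
{\bf An outline of the argument:} In section \ref{sec:prop} we introduce spaces $\cC^{q,j}$ of natural $j$-vector fields depending on $q$ functions, with two commuting differentials: the divergence, and the conformal variation $s$. The hypothesis on $P$ leads to a chain of equations
$$sP=\Div A_1,\quad sA_1=\Div A_2,\quad\dots,\quad sA_{m-1}=\Div A_m,\qquad A_j\in\cC^{j,j}.$$
The last space $\cC^{m,m}$ is a line, so after subtracting a multiple of the Pfaffian we may assume that $A_m=0$. We then work back up the chain and arrive at $s(P-\Div T)=0$. Going down needs an exactness property of $\Div$, and going up needs one of $s$. These are the two parts of Proposition \ref{exact}.

To prove them we look only at terms of lowest degree in the curvature. There $\Div$ is built from the translations of $\R^n$, acting on tensor products of linearized metrics. The cohomology of the translations is computed by the Poincar\'e lemma and an index count (Lemma \ref{vanishing}). The differential $s$, on the other hand, is built from the special conformal transformations. The key point is that in degrees below $n$ there is a nondegenerate form which {\it exchanges} these with the translations (Lemma \ref{duality}). One computation therefore handles both differentials.

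The Lemmas are stated in section \ref{sec:lemmas}, applied in section \ref{sec:derivation} and proved in section \ref{sec:proofs}.

\medskip
{\bf Broad discussion of earlier work:} Precursors of Theorem \ref{main} are due to Gilkey \cite{gilkey1}, for integrals independent of the metric, and to Branson, Gilkey and Pohjanpelto \cite{bgp}, for locally conformally flat metrics.

The work closest to ours comes from the theory of anomalies, where the cohomological formulation goes back to Bonora and his collaborators; see \cite{bpb}. Boulanger \cite{b1} studied chains of ``descent equations'' like the one above. He found the descent of the Euler density, argued that it is the only nontrivial one, and pointed out the connection with the Deser--Schwimmer conjecture. Boulanger, Fran\c{c}ois and Lazzarini \cite{bfl} applied this method directly to global conformal invariants. The strategy of section \ref{sec:prop} is theirs.

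Those papers work in the BRST complex of diffeomorphisms and rescalings. They draw on the general reduction theory of \cite{brandt}, the tensor calculus of \cite{b2} and the Lie algebra cohomology of $\mathfrak{gl}(n)$, and they solve the descent of the Euler density explicitly. The present proof needs none of this as input. As noted in \cite{b1}, one must also decide whether there are further solutions, all of whose terms involve the Weyl tensor. We do not rely on the treatment of that question given there. We answer it by part II of Proposition \ref{exact}, which says that the cohomology groups in which such a descent could end are zero. To our knowledge this vanishing theorem and its proof by duality are new.

Several other ingredients have known antecedents. Part I of Proposition \ref{exact} is a version of the covariant Poincar\'e lemma of \cite{gilkey2,anderson,bdk}. Tensors whose conformal variation involves only $d\phi$, and the normal forms that produce them, appear in \cite{b2,fg}. The elimination of variables in subsection \ref{sec:II} is the method of contractible pairs \cite{brandt}. The form in Lemma \ref{duality} is a Shapovalov form \cite{shapovalov}, and the first step in its construction reflects the classification of invariant operators on the sphere, as used in \cite{gh}. We prove all of these in the form needed.

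What we quote is classical: Weyl's theorem \cite{weyl} that $O(n)$-invariant tensors are linear combinations of products of Kronecker deltas; the resulting description of Riemannian invariants \cite{abp}, recalled in subsection \ref{sec:jets}; the list of conformal Killing fields of $\R^n$; the lemmas of Poincar\'e and Saint-Venant; and the Chern--Gauss--Bonnet theorem.

\section{The exactness Proposition.}
\label{sec:prop}

\subsection{Definitions and terminology.}

We consider partial contractions
\begin{equation}
\label{pcontr}
pcontr(\nabla^{(r_1)}R\otimes\dots\otimes\nabla^{(r_k)}R\otimes
\nabla^{(b_1)}\phi_1\otimes\dots\otimes\nabla^{(b_q)}\phi_q),\qquad b_i\ge1,
\end{equation}
with all free indices raised. The {\it order} of (\ref{pcontr}) is $\sum(r_i+2)+\sum b_i$. Two expressions are identified if they agree on all $n$-dimensional Riemannian manifolds, for all choices of the functions.

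\begin{definition}
For $q,j\ge0$, let $\cC^{q,j}$ be the space of linear combinations $A(g;\phi_1,\dots,\phi_q)$ of partial contractions (\ref{pcontr}), of order $n-j$ and with $j$ free indices, which are antisymmetric both in the free indices and in $\phi_1,\dots,\phi_q$.
\end{definition}

Thus $P\in\cC^{0,0}$, and the vector field $T$ is to be found in $\cC^{0,1}$. The order is chosen so that $A\,dV_g$ is unchanged when $g$ is multiplied by a constant.

For $j\ge1$ define $\Div:\cC^{q,j}\to\cC^{q,j-1}$ by
\begin{equation}
\label{div}
(\Div A)^{i_2\dots i_j}=\nabla_aA^{ai_2\dots i_j}
=(\det g)^{-1/2}\,\partial_a\big((\det g)^{1/2}A^{ai_2\dots i_j}\big).
\end{equation}
Define $s:\cC^{q,j}\to\cC^{q+1,j}$ by
\begin{equation}
\label{s}
(sA)(g;\phi_0,\dots,\phi_q)=\sum_{i=0}^q(-1)^i\ddt
e^{nt\phi_i}A(e^{2t\phi_i}g;\phi_0,\dots,\widehat{\phi_i},\dots,\phi_q).
\end{equation}
By the conformal transformation laws of $\nabla$ and $R$, the right side is a linear combination of partial contractions of order $n-j$. It vanishes when one of the $\phi_i$ is constant, so it does lie in $\cC^{q+1,j}$. We have
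$$s^2=0,\qquad \Div^2=0,\qquad s\Div=\Div s.$$
The first identity holds because rescalings commute. The other two follow from (\ref{div}), which computes $(\Div A)dV_g$ from $A\,dV_g$ by a metric-independent operation. Integrating along $t\mapsto e^{2t\phi}g$, we see that $W\in\cC^{0,0}$ is a local conformal invariant exactly when $sW=0$.

\begin{proposition}
\label{exact}
Let $n=2m\ge4$.

{\rm I.} If $q\ge0$, $j\ge1$ and $A\in\cC^{q,j}$ satisfies $\Div A=0$, then $A\in\Div\cC^{q,j+1}$.

{\rm II.} If $1\le j<m$ and $A\in\cC^{j,j}$ satisfies $sA=0$, then $A\in s\,\cC^{j-1,j}$.
\end{proposition}

\subsection{Theorem \ref{main} follows from Proposition \ref{exact}.}

A {\it descent} of $P$ is a sequence $A_j\in\cC^{j,j}$, $0\le j\le m$, with $A_0=P$ and $sA_{j-1}=\Div A_j$ for $1\le j\le m$.

\medskip
{\it Step 1: If $P$ satisfies the hypothesis of the Theorem, it has a descent.} Moving all derivatives off $\phi$ by the Leibniz rule, write
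$$(sP)(g;\phi)=\phi\,Z(g)+\Div\big(\phi\,J(g)+A(g;\phi)\big)$$
with $Z\in\cC^{0,0}$, $J\in\cC^{0,1}$ and $A\in\cC^{1,1}$. By hypothesis $sP$ integrates to zero for every $\phi$. Hence $Z=0$ on closed manifolds, and so on all manifolds, since $Z$ is local. Taking $\phi=1$ now gives $\Div J=0$. By part I, $J=\Div F$ with $F\in\cC^{0,2}$. Then
$$A_1:=A+\phi J-\Div(\phi F)$$
does not contain $\phi$ undifferentiated. So $A_1\in\cC^{1,1}$ and $sP=\Div A_1$.

If $A_1,\dots,A_j$ have been found, then $\Div sA_j=s^2A_{j-1}=0$. Part I gives $A_{j+1}\in\cC^{j+1,j+1}$ with $sA_j=\Div A_{j+1}$.

\medskip
{\it Step 2: If $P$ has a descent with $A_m=0$, then $P=W+\Div T$ with $sW=0$.} We construct $T_j\in\cC^{j-1,j}$, for $j=m,\dots,1$, such that $\Div A_j=\Div sT_j$. Take $T_m=0$. Given $T_j$, we have
\begin{equation}
\label{up}
s(A_{j-1}-\Div T_j)=\Div A_j-\Div sT_j=0.
\end{equation}
If $j\ge2$, part II gives $T_{j-1}$ with $A_{j-1}-\Div T_j=sT_{j-1}$, and therefore $\Div A_{j-1}=\Div sT_{j-1}$. For $j=1$, (\ref{up}) is our claim, with $T=T_1$.

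\medskip
{\it Step 3: The Pfaffian.} An element of $\cC^{m,m}$ has order $m$ and differentiates each of $m$ functions at least once. It is therefore a multiple of $\nabla\phi_1\wedge\dots\wedge\nabla\phi_m$.

By the Chern--Gauss--Bonnet theorem and Step 1, the Pfaffian has a descent $(A_j')$. We claim that $A'_m\ne0$. Otherwise Step 2 would give $\Pfaff=W+\Div T$. But $W$ vanishes for flat metrics, hence for the round sphere, which is locally conformally flat. This would contradict $\chi(S^n)=2$.

Now let $(A_j)$ be a descent of $P$ and choose $c$ with $A_m=cA_m'$. Then $(A_j-cA_j')$ is a descent of $P-c\Pfaff$ whose last term is zero, and Step 2 proves the Theorem. $\Box$

\section{Reduction of Proposition \ref{exact} to three Lemmas.}
\label{sec:lemmas}

\subsection{Linearized metrics and conformal structures.}

Let $g_0$ be the Euclidean metric on $\R^n$, let $e_1,\dots,e_n$ be the standard basis, and write $\Lambda^j=\Lambda^j\R^n$. Denote by $\cF$, $\cX$ and $\cH$ the spaces of polynomial functions, vector fields and symmetric covariant 2-tensors on $\R^n$. A subscript $l$ selects those whose coefficients are homogeneous of degree $l$. Put $L\xi=\cL_\xi g_0$ and
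$$\overline{\cF}=\cF/\R,\qquad V=\cH/L\cX,\qquad U=\cH/(L\cX+\cF g_0).$$
So $V$ consists of linearized metrics, and $U$ of linearized conformal structures, modulo changes of coordinates.

The Lie algebra $\fe$ of Killing fields is spanned by the translations $\partial_a$ and the rotations $M_{ab}=x_b\partial_a-x_a\partial_b$. The Lie algebra $\fg$ of conformal Killing fields is spanned by these together with
$$E=x\cdot\partial_x,\qquad K_a=2x_aE-|x|^2\partial_a.$$
We will use the relation
\begin{equation}
\label{bracket}
[\partial_a,K_b]=2\delta_{ab}E+2M_{ab}.
\end{equation}

The map $L:\cX_1\to\cH_0$ is onto. The map $L:\cX_2\to\cH_1$ is injective, hence bijective by comparing dimensions. So $V$ and $U$ vanish in degrees $0$ and $1$. For $l\ge2$ there are no nonzero conformal Killing fields in $\cX_{l+1}$. Thus $L$ is injective there, and we can fix $O(n)$-invariant subspaces $N_l$ with
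\begin{equation}
\label{split}
\cH_l=L\cX_{l+1}\oplus\cF_lg_0\oplus N_l\qquad(l\ge2).
\end{equation}
In particular $V_l\cong\cF_l\oplus N_l$ and $U_l\cong N_l$.

For $X\in\fg$ write $LX=2\rho_Xg_0$; for example $\rho_E=1$ and $\rho_{K_a}=2x_a$. Let $X$ act on $\cH$ by
\begin{equation}
\label{action}
Xh=\cL_Xh-2\rho_Xh.
\end{equation}
This is a representation of $\fg$, since it is the Lie derivative of the endomorphism field $g_0^{-1}h$. It descends to $U$, because
$$X(fg_0)=(Xf)g_0,\qquad X(L\xi)=L[X,\xi]+2(\xi\rho_X)g_0.$$
On $U_l$, the field $E$ acts as the scalar $l$ and the $M_{ab}$ generate the action of $SO(n)$. The $\partial_a$ lower the degree by one and the $K_a$ raise it by one.

\begin{definition}
A {\rm module} is a graded space $Y=\bigoplus_{l\ge0}Y_l$ of finite-dimensional representations of $O(n)$, with commuting operators $\partial_a:Y_l\to Y_{l-1}$ that transform under $O(n)$ like the $e_a$. We write $H^j(Y)$ for the cohomology of the complex $\Lambda^\bullet\otimes Y$ with differential
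$$d=\sum_a(e_a\wedge\cdot)\otimes\partial_a.$$
\end{definition}

The spaces $\cF,\overline{\cF},\cX,\cH,V,U,\fe,\fg$ are modules, with $\partial_a$ acting on the coefficients. On tensor products all operators act by the Leibniz rule. Symmetric and exterior powers of a module are direct summands of its tensor powers. Since $O(n)$ is compact, taking invariants preserves exactness and surjectivity; we use this without further comment.

\subsection{The formulation of the three Lemmas.}

Let $\cD$ be the group of formal diffeomorphisms $\psi(x)=x+\sum_{l\ge2}\psi_l(x)$, with $\psi_l\in\cX_l$.

\begin{lemma}[Normal form]
\label{normal}
Every formal metric $g=g_0+h$ with $h(0)=0$ has a unique expression
\begin{equation}
\label{nf}
g=\psi^*\big(e^{2f}(g_0+u)\big),\qquad f=\sum_{l\ge2}f_l,\quad u=\sum_{l\ge2}u_l,
\end{equation}
with $\psi\in\cD$, $f_l\in\cF_l$ and $u_l\in N_l$. The Taylor coefficients of $h$ and those of $(\psi-\mathrm{id},f,u)$ are polynomials in each other. This change of variables fixes zero, commutes with $O(n)$, and has linear part $h=L(\psi-\mathrm{id})+2fg_0+u$. It is homogeneous if the coefficients of $h_l,\psi_{l+1},f_l,u_l$ are given order $l$.
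\end{lemma}

\begin{lemma}[Vanishing]
\label{vanishing}
Let $j\ge1$.

{\rm (a)} For all $k,q\ge0$, \ $H^j(V^{\otimes k}\otimes\overline{\cF}^{\otimes q})^{O(n)}=0$.

{\rm (b)} For all $k\ge1$, \ $\big(H^j(U^{\otimes k})\otimes\Lambda^j\big)^{O(n)}=0$.
\end{lemma}

\begin{lemma}[Duality]
\label{duality}
The spaces $U_l$, $l<n$, carry nondegenerate, symmetric, $O(n)$-invariant bilinear forms such that
\begin{equation}
\label{adjoint}
\langle K_av,w\rangle=\langle v,\partial_aw\rangle\qquad(v\in U_{l-1},\ w\in U_l).
\end{equation}
\end{lemma}

\section{Proof that Proposition \ref{exact} follows from Lemmas \ref{normal}, \ref{vanishing}, \ref{duality}.}
\label{sec:derivation}

\subsection{Invariants as polynomials in jets.}
\label{sec:jets}

Let $h=g-g_0$ and $\phi_1,\dots,\phi_q$ be formal power series vanishing at the origin. Let $\cG^q$ be the space of real polynomials in their Taylor coefficients which are multilinear and antisymmetric in the $\phi_i$, and invariant under simultaneous pull-back of $g,\phi_1,\dots,\phi_q$ by $\cD$. A Taylor coefficient of degree $l$ is given order $l$, and a subscript on $\cG^q$ denotes the order. Evaluation at the origin gives
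\begin{equation}
\label{classical}
\cC^{q,j}=\big(\cG^q_{n-j}\otimes\Lambda^j\big)^{O(n)}.
\end{equation}
This is the classical description of Riemannian invariants \cite{abp}. Indeed, by passing to normal coordinates one writes any element of $\cG^q$ as a polynomial in the components of $\nabla^{(r)}R$ and $\nabla^{(b)}\phi_i$ at the origin. Weyl's theorem then identifies the $O(n)$-equivariant polynomials with linear combinations of contractions.

Formula (\ref{s}), in which $e^{nt\phi_i}=1$ at the origin, defines $s$ on $\cG=\bigoplus_q\cG^q$. It is the Chevalley--Eilenberg differential of the abelian Lie algebra of rescalings, so it is an antiderivation for the exterior product of antisymmetric forms in the $\phi_i$. It preserves the order, commutes with $O(n)$, and is compatible with (\ref{classical}).

Write $g$ in the form (\ref{nf}) and put $\omega=\phi\circ\psi^{-1}$. Then $(g,\phi)\mapsto(\psi,f,u,\omega)$ is an invertible polynomial change of variables. Pull-back by $\chi\in\cD$ replaces $\psi$ by $\psi\circ\chi$ and fixes $f,u,\omega$. Hence $\cG$ is a free graded-commutative algebra:
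\begin{equation}
\label{free}
\cG=\R[u,f]\otimes\Lambda[\omega].
\end{equation}
Here and below, a series inside square brackets stands for the list of its independent Taylor coefficients. We put $\cB=\R[u]$.

We say that $A\in\cG^q$ has {\it length at least $k$} if it has no terms of degree less than $k$ in $h$. Its part of degree $k$ in $h$ is then its {\it leading term} $A^{(k)}$. By Lemma \ref{normal} and (\ref{split}), to first order in $h$ the pair $(f,u)$ is the class of $h$ in $V$, and $u$ is its class in $U$. Also $\omega=\phi$ when $h=0$. So (\ref{free}) shows that $A\mapsto A^{(k)}$ gives $O(n)$-equivariant surjections
\begin{align}
\{A\in\cG^q_l\text{ of length at least }k\}&\longrightarrow\big((S^kV\otimes\Lambda^q\overline{\cF})_l\big)^*,\label{leadG}\\
\{B\in\cB_l\text{ of length at least }k\}&\longrightarrow\big((S^kU)_l\big)^*.\label{leadB}
\end{align}
Their kernels consist of the elements of length at least $k+1$. An element of order $l$ and length greater than $l$ is zero. To prove that a cocycle is exact, it therefore suffices to show that its length can always be increased by subtracting a coboundary.

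\subsection{Derivation of part I.}

Let $A\in\cC^{q,j}$ have length at least $k$, and put $Y=S^kV\otimes\Lambda^q\overline{\cF}$. By (\ref{classical}) and (\ref{leadG}), $A^{(k)}$ is an invariant linear functional on $\Lambda^j\otimes Y_{n-j}$. For polynomial $h$ and $\phi_i$, and any point $x$,
$$A(g_0+\epsilon h;\phi_1,\dots)(x)=\epsilon^kA^{(k)}\big(h(x+\cdot);\phi_1(x+\cdot),\dots\big)+O(\epsilon^{k+1}).$$
(The linear change of coordinates which makes the metric equal to $g_0$ at $x$ is $\mathrm{id}+O(\epsilon)$, so it affects only the error term.) Substituting into (\ref{div}), we see that $\Div A$ has length at least $k$ and that
\begin{equation}
\label{leaddiv}
(\Div A)^{(k)}=A^{(k)}\circ d.
\end{equation}

Now suppose that $j\ge1$ and $\Div A=0$, so that $A^{(k)}\circ d=0$. By Lemma \ref{vanishing}(a), the complex $(\Lambda^\bullet\otimes Y)^{O(n)}$ is exact in degree $j$, and hence so is its graded dual. Thus $A^{(k)}=\lambda\circ d$ for an invariant functional $\lambda$ on $\Lambda^{j+1}\otimes Y_{n-j-1}$. By (\ref{leadG}), $\lambda$ is the leading term of some $A'\in\cC^{q,j+1}$. By (\ref{leaddiv}), $A-\Div A'$ has length at least $k+1$. $\Box$

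\subsection{Derivation of part II.}
\label{sec:II}

{\it Step 1: Elimination of $f$ and of the higher derivatives of $\phi$.} The linear coefficients of $\omega$ are $\Upsilon_a=\partial_a\phi(0)$. They do not depend on $g$, so $s\Upsilon_a=0$. Let $\omega'$ be the remaining part of $\omega$.

If $d\phi(0)=0$, then $\omega=\omega'$ and
$$e^{2\phi}g=\psi^*\big(e^{2(f+\omega')}(g_0+u)\big)$$
is the normal form of $e^{2\phi}g$. This has two consequences.

First, $sf-\omega'$ vanishes when $\Upsilon=0$, so its coefficients lie in $\sum_a\Upsilon_a\cG^0$. We may therefore replace the generators $\omega'$ in (\ref{free}) by $sf$.

Second, $\cB$ consists precisely of the elements of $\cG^0$ that are invariant under all rescalings with $d\phi(0)=0$. So for $B\in\cB$,
\begin{equation}
\label{sB}
sB=\sum_a\Upsilon_aB_a,\qquad B_a(g)=\ddt B(e^{2tx_a}g),
\end{equation}
with $B_a\in\cG^0$. Since rescalings commute, in fact $B_a\in\cB$.

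It follows that $\cG$ is a tensor product of two subcomplexes:
$$\cG=\big(\Lambda[\Upsilon]\otimes\cB\big)\otimes\big(\R[f]\otimes\Lambda[sf]\big).$$
The second is the polynomial de Rham complex in the coefficients of $f$, whose cohomology consists of the constants. So the inclusion of $\Lambda[\Upsilon]\otimes\cB$ in $\cG$ is an isomorphism in cohomology. It respects the order and the action of $O(n)$. Identify $\Upsilon_a$ with $e_a$, and recall that it has order one. By (\ref{classical}), part II is then equivalent to the exactness of
\begin{equation}
\label{three}
\begin{split}
(\Lambda^{j-1}\otimes\cB_{n-2j+1}\otimes\Lambda^j)^{O(n)}
&\xrightarrow{\ s\ }(\Lambda^{j}\otimes\cB_{n-2j}\otimes\Lambda^j)^{O(n)}\\
&\xrightarrow{\ s\ }(\Lambda^{j+1}\otimes\cB_{n-2j-1}\otimes\Lambda^j)^{O(n)}.
\end{split}
\end{equation}
Since $j\ge1$, {\it all three subscripts are less than $n$}.

\medskip
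{\it Step 2: The leading term of $s$.} The field $K_a$ vanishes to second order at the origin, so its flow lies in $\cD$. Thus any $B\in\cB$ has derivative zero at $g=g_0+h$ in the direction $\cL_{K_a}g$. By (\ref{action}),
$$\cL_{K_a}g=4x_ag+K_ah.$$
Comparing with (\ref{sB}), we obtain
$$B_a(g)=-\frac12\,\ddt B(g_0+h+tK_ah).$$
Since $h\mapsto K_ah$ is linear, the map $B\mapsto B_a$ preserves the degree in $h$. So if $B$ has length at least $k$, then so does $B_a$, and $B_a^{(k)}=-\frac12B^{(k)}\circ K_a$ as functionals on $S^kU$.

For $l<n$, the space $(S^kU)_l$ involves only the $U_i$ with $i<n$. The forms of Lemma \ref{duality} therefore identify it with its dual, and by (\ref{adjoint}) they turn $\lambda\mapsto\lambda\circ K_a$ into $\partial_a$. With this identification, the leading terms in (\ref{three}) lie in $\Lambda^\bullet\otimes S^kU\otimes\Lambda^j$, and
\begin{equation}
\label{leads}
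(sA)^{(k)}=-\tfrac12\,dA^{(k)}.
\end{equation}

\medskip
{\it Step 3: Conclusion.} Let $A$ lie in the middle space of (\ref{three}), with $sA=0$ and length at least $k$. As $j<m$, the order $n-2j$ is positive, so we may assume that $k\ge1$. By (\ref{leads}), $dA^{(k)}=0$. By Lemma \ref{vanishing}(b), $A^{(k)}=d\lambda$ for some invariant
$$\lambda\in\Lambda^{j-1}\otimes(S^kU)_{n-2j+1}\otimes\Lambda^j.$$
By (\ref{leadB}), $\lambda$ is the leading term of an element $A'$ of the first space in (\ref{three}). By (\ref{leads}), $A+2sA'$ has length at least $k+1$. $\Box$

\section{Proof of the three Lemmas.}
\label{sec:proofs}

\subsection{Proof of Lemma \ref{normal}.}

Put $f_1=u_1=0$. The part of (\ref{nf}) of degree $l\ge1$ reads
$$h_l=L\psi_{l+1}+2f_lg_0+u_l+Q_l,$$
where $Q_l$ is a polynomial of order $l$, without constant or linear terms, in the coefficients of $\psi_{i+1},f_i,u_i$ for $i<l$. By (\ref{split}) and the bijectivity of $L:\cX_2\to\cH_1$, this equation determines $(\psi_{l+1},f_l,u_l)$ as a linear function of $h_l-Q_l$. All the claims follow by induction on $l$, equivariance being a consequence of uniqueness. $\Box$

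\subsection{Proof of Lemma \ref{vanishing}.}

{\it Step 1: Shifting the degree.} For any module $Y$,
\begin{equation}
\label{poincare}
H^j(\cF\otimes Y)=0\qquad(j\ge1).
\end{equation}
To see this, write $\partial_a^{\cF}$ and $\partial_a^Y$ for the operators on the two factors. The map $\Phi=\exp(\sum_ax_a\partial_a^Y)$ is an automorphism of $\cF\otimes Y$, since its series terminates on each element. It satisfies $\partial_a^{\cF}\Phi=\Phi(\partial_a^{\cF}+\partial_a^Y)$. So it conjugates $d$ to the de Rham differential on $Y$-valued polynomial forms, and (\ref{poincare}) is the Poincar\'e lemma.

Consider the exact sequences
\begin{gather*}
0\to\R\to\cF\to\overline{\cF}\to0,\\
0\to\fe\to\cX\xrightarrow{L}\cH\to V\to0,\\
0\to\fg\to\cX\xrightarrow{L}\cH/\cF g_0\to U\to0.
\end{gather*}
All maps commute with $O(n)$ and with the $\partial_a$. Each middle term is the tensor product of $\cF$ with a finite-dimensional space. Split the last two sequences into short exact sequences, tensor with any module $Y$, and apply (\ref{poincare}) in the long exact cohomology sequences. For $j\ge1$ we get $O(n)$-equivariant isomorphisms
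\begin{gather*}
H^j(\overline{\cF}\otimes Y)\cong H^{j+1}(Y),\\
H^j(V\otimes Y)\cong H^{j+2}(\fe\otimes Y),\qquad
H^j(U\otimes Y)\cong H^{j+2}(\fg\otimes Y).
\end{gather*}
Applying these to one factor after another gives
$$H^j(V^{\otimes k}\otimes\overline{\cF}^{\otimes q})\cong H^{j+2k+q}(\fe^{\otimes k}),\qquad
H^j(U^{\otimes k})\cong H^{j+2k}(\fg^{\otimes k}).$$

\medskip
{\it Step 2: Counting indices.} By Weyl's theorem, the invariants in $\Lambda^r\otimes(\R^n)^{\otimes p}$ are spanned by pairings of the $r+p$ indices. A pairing that joins two indices of $\Lambda^r$ gives zero. So there are no nonzero invariants if $p<r$. If $p=r$, they are spanned by $\sum(e_{a_1}\wedge\dots\wedge e_{a_r})\otimes e_{a_1}\otimes\dots\otimes e_{a_r}$.

As representations of $O(n)$, $\fe=\Lambda^2\oplus\Lambda^1$ and $\fg=\Lambda^2\oplus\Lambda^1\oplus\Lambda^1\oplus\Lambda^0$, where $\Lambda^2$ is spanned by the $M_{ab}$. Each factor $\fe$ or $\fg$ thus supplies at most two indices. Since $j+2k+q>2k$, the space $\Lambda^{j+2k+q}\otimes\fe^{\otimes k}$ has no nonzero invariants. This proves (a).

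In $\Lambda^{j+2k}\otimes\fg^{\otimes k}\otimes\Lambda^j$ there are enough indices only if every factor $\fg$ contributes its summand $\Lambda^2$. So every invariant is a multiple of
$$\Theta=\theta_1\wedge\dots\wedge\theta_k\wedge I.$$
Here $\theta=\sum_{a,b}(e_a\wedge e_b)\otimes M_{ab}$, the subscript $i$ places $M_{ab}$ in the $i$-th factor $\fg$, and $I\in\Lambda^j\otimes\Lambda^j$ is the identity, viewed as a constant $\Lambda^j$-valued $j$-form. By (\ref{bracket}),
$$\theta=d\kappa,\qquad\text{where }\kappa=\tfrac12\sum_be_b\otimes K_b.$$
As $k\ge1$, it follows that $\Theta=d(\kappa_1\wedge\theta_2\wedge\dots\wedge\theta_k\wedge I)$ is exact. This proves (b). $\Box$

\subsection{Proof of Lemma \ref{duality}.}

{\it Step 1: If $3\le l<n$, then $U_l=\sum_aK_aU_{l-1}$.} Identify $h\in\cH$ with the polynomial $h(x,y)=h_{ij}(x)y_iy_j$, so that $g_0=|y|^2$. Then (\ref{action}) becomes
$$K_a=2x_a(x\cdot\partial_x)-|x|^2\partial_{x_a}+2y_a(x\cdot\partial_y)-2(x\cdot y)\partial_{y_a}.$$
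We must show that the subspace $\mathcal{I}=\sum_aK_a\cH_{l-1}+|y|^2\cF_l$ is all of $\cH_l$. For a polynomial $p(x,y)$ of bidegree $(l-2,2)$, $(l-1,1)$ and $(l,2)$ respectively, Euler's identity gives
\begin{align*}
\sum_aK_a(x_ap)&=(l-n)|x|^2p,\\
\sum_aK_a(y_ap)&=2(l-n-1)(x\cdot y)p-|x|^2(y\cdot\partial_x)p+2|y|^2(x\cdot\partial_y)p,\\
\sum_aK_a(\partial_{x_a}p)&=2\big[l(l-2)+(x\cdot\partial_y)(y\cdot\partial_x)\big]p-|x|^2\Delta_xp-2(x\cdot y)(\partial_x\cdot\partial_y)p.
\end{align*}
Since $l<n$, the first identity shows that $\mathcal{I}$ contains all multiples of $|x|^2$ in $\cH_l$. The second then shows that it contains all multiples of $x\cdot y$. By the third, $\mathcal{I}$ contains the image of the operator in square brackets.

Give the polynomials in $(x,y)$ the Fischer inner product, for which multiplication by a variable is adjoint to differentiation in that variable. Then $x\cdot\partial_y$ is the adjoint of $y\cdot\partial_x$. Since $l\ge3$, the operator in square brackets is positive definite on $\cH_l$, and hence onto.

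\medskip
{\it Step 2: If $l\ge3$, $w\in U_l$ and $\partial_aw=0$ for all $a$, then $w=0$.} This is the linearized Weyl--Schouten theorem. Let $h\in\cH_l$ represent $w$, and let $\mathsf{W}$ and $\mathsf{P}$ be its linearized Weyl and Schouten tensors. The map $h\mapsto\mathsf{W}$ has constant coefficients and annihilates $L\cX+\cF g_0$, so $\partial_a\mathsf{W}=0$. As $\mathsf{W}$ is homogeneous of degree $l-2>0$, it vanishes.

Since $n\ge4$, the second Bianchi identity now gives $\partial_a\mathsf{P}_{bc}=\partial_b\mathsf{P}_{ac}$. Hence $\mathsf{P}_{ab}=\partial_a\partial_bf$ for a polynomial $f$. The linearized Schouten tensor of $2fg_0$ is $-\partial_a\partial_bf$, so $h+2fg_0$ has zero linearized curvature. By Saint-Venant's lemma, this means that $h+2fg_0\in L\cX$. Thus $w=0$.

\medskip
{\it Step 3: Construction of the forms.} On $U_2$ take any invariant inner product; (\ref{adjoint}) holds there because $U_1=0$. Let $3\le l<n$, and suppose that the forms have been constructed in degrees less than $l$. For $v,w\in U_{l-1}$, (\ref{bracket}) and (\ref{adjoint}) give
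$$\langle v,\partial_aK_bw\rangle=\langle\partial_bv,\partial_aw\rangle+2(l-1)\delta_{ab}\langle v,w\rangle+2\langle v,M_{ab}w\rangle.$$
Since $M_{ab}=-M_{ba}$ is skew-adjoint, the right side is unchanged when $(a,v)$ and $(b,w)$ are exchanged. Therefore
$$\beta\big((v_a),(w_b)\big)=\sum_{a,b}\langle v_a,\partial_aK_bw_b\rangle$$
is a symmetric invariant bilinear form on $\R^n\otimes U_{l-1}$. It depends on $(w_b)$ only through $\sum_bK_bw_b$, and so, by symmetry, on $(v_a)$ only through $\sum_aK_av_a$. By Step 1 it descends to a symmetric invariant form on $U_l$, which satisfies (\ref{adjoint}) by construction.

Finally, let $w\in U_l$ be orthogonal to all of $U_l$. By (\ref{adjoint}), each $\partial_aw$ is orthogonal to $U_{l-1}$ and hence zero. By Step 2, $w=0$. So the new form is nondegenerate. $\Box$

\medskip
This completes the proof of Proposition \ref{exact}, and with it the proof of Theorem \ref{main}.

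\end{document}
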